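# Explicit tensors of rank 5n − o(n)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct explicit $n\times n\times n$ tensors with entries in $\{0,1\}$ whose rank is at least $5n-o(n)$ over every field. The best previous bounds were $3n-O(\log n)$ over general fields, including $\mathbb C$, and $3.52n$ over $\mathbb F_2$. The main step is a lower bound of $4n-o(n)$ for a tensor with only $n^{o(1)}$ slices. It also doubles the leading constant for explicit tensors of every odd order at least five, and gives explicit cubic forms of Waring rank at least $5n-o(n)$. As in Landsberg's bound for matrix multiplication, we apply a Koszul flattening to a few slices chosen after seeing an optimal decomposition. The difference is that we choose the slices so that the flattening almost vanishes.

## 1. Introduction

The rank of a tensor is the least number of rank-one tensors that sum to it. A general complex $n\times n\times n$ tensor has rank about $n^2/3$. Finding *explicit* tensors of high rank, meaning tensors computable in polynomial time, is a basic problem of algebraic complexity theory; see the survey [Bl2].

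### Previous results

- Alexeev, Forbes and Tsimerman [AFT] gave explicit $n\times n\times n$ tensors of rank at least $3n-O(\log n)$ over every field. For fixed order $2q+1$ they obtained $2n^q+n-O(\log n)$.
- Landsberg [La], building on Bläser [Bl1] and Landsberg–Ottaviani [LO], proved the bound $3n-o(n)$ for multiplying complex $\sqrt n\times\sqrt n$ matrices.
- Over $\mathbb F_2$, coding theory gives $3.52n$. This goes back to Brown and Dobkin [BD]; see also [BHHKK].
- For $k\times n\times n$ tensors with $k=o(n)$, the best leading constant is $2$ [AFT, Dv].
- For explicit complex cubic forms in $n$ variables, the best Waring rank bounds I know of are about $2n$; see for example [CGV].
- For border rank over $\mathbb C$, Lovitz [Lo] recently improved the bound $2.02n$ of Landsberg and Michałek [LM] to $3n-o(n)$.

The first open question in [Lo], from October 2026, reads: "Can we find explicit tensors of border rank (or even, tensor rank) greater than $3n$?" We answer it for tensor rank.

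### New results

Put $\Delta(n)=n/(\log\log n)^{1/5}$.

**Theorem 1.** There are explicit families of the following objects.

- **(a)** $n\times n\times n$ tensors of rank at least $5n-O(\Delta(n))$ over every field.
- **(b)** $k\times n\times n$ tensors, with $k=n^{o(1)}$, of rank at least $4n-O(\Delta(n))$ over every field.
- **(c)** For each fixed $q\ge2$, tensors of order $2q+1$ and side $n$, of rank at least $(4-o(1))n^q$ over every field.
- **(d)** Cubic forms in $n$ variables of Waring rank at least $5n-O(\Delta(n))$ over every field of characteristic other than $2$ and $3$.

All coefficients are $0$ or $1$ and do not depend on the field. Each can be computed from its indices in time polynomial in $\log n$.

The tensor in (b) is essentially the bilinear map $(H,\psi)\mapsto H\psi$. Here $\psi\in(\mathbb F^2)^{\otimes\ell}$, and $H$ is a sum of operators that each act on about $\ell^{2/3}$ tensor factors.

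### The method

Landsberg's idea in [La] is to fix an optimal decomposition first, and then choose a few slices adapted to it. He chooses them so that many terms of the decomposition disappear while the Koszul flattening stays invertible.

We make the opposite choice: every term survives, while the Koszul flattening vanishes on almost the whole input space. This is possible when the slices are spanned by an irreducible family of low-rank matrices.

A decomposition factors the Koszul flattening as a product of two maps. When the product is zero, the ranks of the two maps *add*. Each can account for $2n$ terms, which gives the threshold $4n$. Below that threshold we obtain both a large kernel and a large cokernel, and we show that this contradicts a strong form of dimension expansion. The last $n$ in (a) comes from the substitution method, as in [La].

Several other ingredients have precedents. Dvir [Dv] used ordinary dimension expansion to prove rank $(2-\varepsilon)n$. A generic rank-one matrix on which no term vanishes is used by Shitov and by Yang for thin matrix products; see [Ya]. Lemma 3 uses the standard fact that tensoring with a free module over a Hopf algebra gives a free module. Lemma 4 reduces to the total influence bound for monotone Boolean functions. Lemma 5 is a Harder–Narasimhan argument, and Lemma 7 is modelled on Langton's semistable reduction [Lan]. The use of leading terms in Section 5 follows the theory of monotone expanders [DW]. All the statements needed are proved below, except for McDiarmid's inequality.

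## 2. A criterion for rank 4n

Rank cannot increase under field extension. We therefore assume throughout that $\mathbb F$ is algebraically closed, and in particular infinite. All vector spaces are finite-dimensional.

For a linear space $\mathcal X$ of matrices, let $R(\mathcal X)$ be the least number of rank-one matrices whose span contains $\mathcal X$. This is the rank of any tensor whose slices span $\mathcal X$.

Let $\dim B=n$ and let $\mathcal X\subseteq\operatorname{End}(B)$ be a subspace. For a vector space $U$ and a subspace $P\subseteq B\otimes U$, put
$$\mathcal XP=\operatorname{span}\{(X\otimes1)z:X\in\mathcal X,\ z\in P\}.$$
We abbreviate $(X\otimes 1)z$ to $Xz$.

**Definition.**

1. $\mathcal X$ is *$\kappa$-thin* if it is spanned by the values of a polynomial map $\varphi:\mathbb F^e\to\mathcal X$, and all these values have rank at most $\kappa$.
2. $P\subseteq B\otimes U$ is *$L$-full* if every subspace $U'\subseteq U$ satisfies
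$$\dim P-\dim\bigl(P\cap(B\otimes U')\bigr)\ge L\,(\dim U-\dim U').$$
The left side is the dimension of the image of $P$ in $B\otimes(U/U')$.
3. $\mathcal X$ is *$(N,\eta)$-spreading* if, whenever $\dim U\le N$ and $P\subseteq B\otimes U$ is $\eta n$-full,
$$\dim\mathcal XP\ge(1-\eta)\,n\dim U.$$

For $N=1$, the third condition is the dimension-spreading property of [Dv].

**Theorem 2.** Let $0<\varepsilon<1$, and let $m>324\,\varepsilon^{-5}$ be an integer. Suppose that $\mathcal XB=B$, that $\mathcal X$ is $\frac{\varepsilon n}{3m}$-thin, and that $\mathcal X$ is $(2^m,\varepsilon/3)$-spreading. Then
$$R(\mathcal X)>4(1-\varepsilon)n.$$

We prove this in Sections 3 and 4. Section 5 constructs spaces satisfying the hypotheses, and Section 6 deduces Theorem 1.

## 3. Three lemmas on the exterior algebra

Let $\Lambda=\bigoplus_p\Lambda^p$ be the exterior algebra of $\mathbb F^m$. Modules are graded left modules. The space $B$ has degree zero, and $\Lambda$ acts on $B\otimes\Lambda$ through the second factor.

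Fix a real number $t>0$. The *weighted dimension* of a graded space $M$ is
$$|M|=\sum_p t^p\dim M_p.$$
It is additive on direct sums and multiplicative on tensor products. If $u:M\to M'$ has degree one, then
$$|\operatorname{im}u|=t\,(|M|-|\ker u|).$$
For nonzero $\alpha\in\mathbb F^m$,
$$|\Lambda|=(1+t)^m,\qquad |\alpha\Lambda|=\frac t{1+t}|\Lambda|.\tag{1}$$

Given $c_1,\dots,c_r\in B$ and $\alpha_1,\dots,\alpha_r\in\mathbb F^m$, define for each module $W$
$$Y(W)=\sum_{\rho=1}^r c_\rho\otimes\alpha_\rho W\ \subseteq\ B\otimes W.\tag{2}$$
The first lemma says that the relative size of $Y(W)$ is largest when $W$ is free.

**Lemma 3.** For every module $W$, we have $|Y(W)|\,|\Lambda|\le|Y(\Lambda)|\,|W|$.

*Proof.* For $x\in\mathbb F$, let $\alpha\in\mathbb F^m$ act on $\Lambda\otimes W$ by
$$\alpha\cdot(\lambda\otimes w)=x\,\alpha\lambda\otimes w+(-1)^{\deg\lambda}\lambda\otimes\alpha w.$$
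This operator is linear in $\alpha$, has degree one, and has square zero. It therefore defines a module $M_x$.

Suppose $x\ne0$, and consider the map $\lambda\otimes w\mapsto\lambda\cdot(1\otimes w)$. It is a graded homomorphism to $M_x$ from the module $\Lambda\otimes W$ with action on the first factor only. It sends $\lambda\otimes w$ to $x^{\deg\lambda}\lambda\otimes w$ plus terms of lower degree in the first factor, so it is an isomorphism. Hence $|Y(M_x)|=|Y(\Lambda)|\,|W|$.

For $x=0$ we have $\alpha M_0=\Lambda\otimes\alpha W$, so $|Y(M_0)|=|\Lambda|\,|Y(W)|$.

In each degree, the dimension of $Y(M_x)$ is the rank of a matrix with entries polynomial in $x$. Its rank at $x=0$ is at most its rank at a general $x$. Summing over degrees with the weights $t^p$ proves the lemma. ∎

For a module $W$ and $\alpha\in\mathbb F^m$, we have $\alpha W\subseteq\ker(\alpha|_W)$. Put
$$h_W(\alpha)=|\ker(\alpha|_W)|-|\alpha W|=|W|-(1+t^{-1})|\alpha W|.\tag{3}$$
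The second lemma says that, for an ideal, this gap is small on average over any basis.

**Lemma 4.** If $W\subseteq\Lambda$ is a graded ideal and $\beta_1,\dots,\beta_m$ is any basis of $\mathbb F^m$, then
$$\sum_{i=1}^m h_W(\beta_i)\le\sqrt{mt}\;|\Lambda|.$$

*Proof.* Order the monomials $\beta_S$, for $S\subseteq\{1,\dots,m\}$, by the value of $\sum_{i\in S}2^i$. Let $\mathcal F$ be the family of sets $S$ such that $\beta_S$ is the leading monomial of a homogeneous element of $W$. Let $W'$ be the span of these monomials. Then $|W'|=|W|$.

If $w$ has leading monomial $\beta_S$ and $i\notin S$, then $\beta_iw$ has leading monomial $\beta_{S\cup\{i\}}$. So $W'$ is an ideal, and $|\beta_iW'|\le|\beta_iW|$. By (3), $h_W(\beta_i)\le h_{W'}(\beta_i)$.

Let $S$ be a random set containing each element independently with probability $\theta=t/(1+t)$. Counting monomials gives
$$\frac{h_{W'}(\beta_i)}{|\Lambda|}=\Pr[S\in\mathcal F,\ i\in S]-t\Pr[S\in\mathcal F,\ i\notin S].$$
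Summing over $i$ and applying Cauchy–Schwarz,
$$\sum_i\frac{h_{W'}(\beta_i)}{|\Lambda|}=(1+t)\,\mathbb E\bigl[\mathbf 1_{S\in\mathcal F}\,(\#S-\theta m)\bigr]\le(1+t)\sqrt{m\theta(1-\theta)}=\sqrt{mt}.\qquad∎$$

**Lemma 5.** Let $Z\subseteq B\otimes\Lambda$ be a graded submodule, and let $L>0$. There is a graded ideal $W\subseteq\Lambda$ such that, for every $p$, the space $P_p=Z_p\cap(B\otimes W_p)$ is $L$-full in $B\otimes W_p$ and satisfies
$$\dim P_p\ge\dim Z_p-L\dim\Lambda^p.$$

*Proof.* For a subspace $V\subseteq\Lambda^p$, put
$$g_p(V)=\dim\bigl(Z_p\cap(B\otimes V)\bigr)-L\dim V.$$
Let $W_p$ be a maximizer of $g_p$ of largest dimension. Comparing $W_p$ with its subspaces shows that $P_p$ is $L$-full. Comparing it with $\Lambda^p$ gives the bound on $\dim P_p$.

It remains to show that $\alpha W_p\subseteq W_{p+1}$ for $\alpha\in\mathbb F^m$. Put
$$V=W_{p+1}+\alpha W_p,\qquad K=\{w\in W_p:\alpha w\in W_{p+1}\}.$$
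Multiplication by $\alpha$ induces an isomorphism $W_p/K\cong V/W_{p+1}$. Since $Z$ is a submodule, it also induces an injection
$$P_p\big/\bigl(P_p\cap(B\otimes K)\bigr)\ \hookrightarrow\ \bigl(Z_{p+1}\cap(B\otimes V)\bigr)\big/P_{p+1}.$$
By fullness, the left side has dimension at least $L\dim(W_p/K)=L\dim(V/W_{p+1})$. Hence $g_{p+1}(V)\ge g_{p+1}(W_{p+1})$. The choice of $W_{p+1}$ forces $V=W_{p+1}$. ∎

## 4. Proof of Theorem 2

Suppose that $r=R(\mathcal X)\le4(1-\varepsilon)n$. Fix an optimal decomposition
$$Xy=\sum_{\rho=1}^r a_\rho(X)\,b_\rho(y)\,c_\rho\qquad(X\in\mathcal X,\ y\in B),\tag{4}$$
with $a_\rho\in\mathcal X^*$, $b_\rho\in B^*$ and $c_\rho\in B$. Each $a_\rho$ is nonzero, by minimality. The $c_\rho$ span $B$, because $\mathcal XB=B$. For $z\in B\otimes\Lambda$, write $z(\rho)=(b_\rho\otimes1)z\in\Lambda$.

### Step 1. Choose slices adapted to the decomposition

From $\{1,\dots,r\}$, repeatedly remove a set of $m$ indices whose functionals $a_\rho$ are linearly independent, for as long as possible. Call these sets $G_1,\dots,G_g$. Then $g\le4n/m$. Let $G_0$ be the set of remaining indices. The space $E=\operatorname{span}\{a_\rho:\rho\in G_0\}$ has dimension less than $m$.

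Let $\varphi$ be the map in the definition of thinness. We choose values $f_1,\dots,f_m$ of $\varphi$ and put
$$\alpha_\rho=\bigl(a_\rho(f_1),\dots,a_\rho(f_m)\bigr)\in\mathbb F^m.$$
We require that every linearly independent set of at most $m$ of the $a_\rho$ gives linearly independent vectors $\alpha_\rho$.

Such a choice exists. Suppose $a_{\rho_1},\dots,a_{\rho_j}$ are independent, with $j\le m$. Since the values of $\varphi$ span $\mathcal X$, the determinant of $(a_{\rho_i}(f_{i'}))_{i,i'\le j}$ is a nonzero polynomial in the parameters of $f_1,\dots,f_m$. There are finitely many such polynomials, and we choose the parameters so that none vanishes.

Let $B_0=\bigcap_i\ker f_i$. The choice has four consequences.

- **(i)** Every $\alpha_\rho$ is nonzero.
- **(ii)** For $1\le j\le g$, the vectors $\alpha_\rho$ with $\rho\in G_j$ form a basis of $\mathbb F^m$.
- **(iii)** For every $X\in\mathcal X$ there is $f\in\operatorname{span}(f_1,\dots,f_m)$ with $a_\rho(X-f)=0$ for all $\rho\in G_0$. Indeed, $a\mapsto(a(f_i))_i$ is injective on $E$, so the evaluations at the $f_i$ span $E^*$.
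- **(iv)** $\dim B_0\ge(1-\varepsilon/3)n$, because each $f_i$ has rank at most $\varepsilon n/(3m)$.

### Step 2. Choose the weight

Define $Y$ by (2), using these $c_\rho$ and $\alpha_\rho$. The ratio $|Y(\Lambda)|/(n|\Lambda|)$ is a continuous function of $t>0$. It tends to $0$ as $t\to0$, since $Y(\Lambda)$ is zero in degree zero.

Some $n$ of the $c_\rho$ form a basis of $B$. By (i) and (1), the ratio is therefore at least $t/(1+t)$, which tends to $1$ as $t\to\infty$. So we can fix $t$ with
$$|Y(\Lambda)|=(1-\varepsilon)\,n|\Lambda|.\tag{5}$$
For this value, $t/(1+t)\le1-\varepsilon$, and hence $t<1/\varepsilon$.

### Step 3. Factor the Koszul flattening

Consider the maps
$$B_0\otimes\Lambda\ \xrightarrow{\ u\ }\ \bigoplus_{\rho=1}^r\alpha_\rho\Lambda\ \xrightarrow{\ v\ }\ B\otimes\Lambda,$$
where
$$u(z)=(\alpha_\rho z(\rho))_\rho,\qquad v\bigl((w_\rho)_\rho\bigr)=\sum_\rho c_\rho\otimes w_\rho.$$
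The map $u$ has degree one. The map $v$ has degree zero and image $Y(\Lambda)$.

The composite is the Koszul flattening of the slices $f_1,\dots,f_m$. Indeed, if $\xi_1,\dots,\xi_m$ is the standard basis of $\mathbb F^m$, then (4) gives
$$vu(y\otimes\lambda)=\sum_{i=1}^m f_iy\otimes\xi_i\lambda.$$
This is zero for $y\in B_0$. Thus $\operatorname{im}u\subseteq\ker v$.

Put $Z=\ker u$. It is a graded submodule of $B\otimes\Lambda$, because elements of $\mathbb F^m$ anticommute. Comparing weighted dimensions in the middle term gives
$$t\bigl(\dim B_0\cdot|\Lambda|-|Z|\bigr)+|Y(\Lambda)|\le r\,\frac t{1+t}\,|\Lambda|.$$
Divide by $tn|\Lambda|$, and use (5) and the assumed bound on $r$:
$$\frac{\dim B_0}n-\frac{|Z|}{n|\Lambda|}\le(1-\varepsilon)\Bigl(\frac4{1+t}-\frac1t\Bigr)\le1-\varepsilon.$$
The last inequality is equivalent to $4t\le(1+t)^2$. By (iv),
$$|Z|\ge\tfrac23\varepsilon\,n|\Lambda|.\tag{6}$$

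### Step 4. Contradict spreading

Apply Lemma 5 with $L=\varepsilon n/3$. It gives an ideal $W$ and a graded space $P=\bigoplus_pP_p=Z\cap(B\otimes W)$. We have $n|W|\ge|P|\ge|Z|-L|\Lambda|$, so (6) gives
$$|W|\ge\tfrac13\varepsilon\,|\Lambda|.\tag{7}$$
Each $P_p$ is $(\varepsilon n/3)$-full in $B\otimes W_p$, and $\dim W_p\le2^m$. Applying the spreading hypothesis in each degree gives
$$|\mathcal XP|\ge(1-\varepsilon/3)\,n|W|.\tag{8}$$

We now bound $|\mathcal XP|$ from above. Take $X\in\mathcal X$ and $z\in P$, and choose $f$ as in (iii). Since $z\in B_0\otimes\Lambda$, we have $fz=0$. Therefore
$$Xz=(X-f)z=\sum_{\rho\notin G_0}a_\rho(X-f)\,c_\rho\otimes z(\rho).$$
Here $z(\rho)\in W$ and $\alpha_\rho z(\rho)=0$. It follows that
$$\mathcal XP\subseteq\sum_{\rho\notin G_0}c_\rho\otimes\ker(\alpha_\rho|_W).$$
Replacing one space $\ker(\alpha_\rho|_W)$ by its subspace $\alpha_\rho W$ lowers the weighted dimension of this sum by at most $h_W(\alpha_\rho)$. After all the replacements, the sum lies in $Y(W)$. Hence
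$$|\mathcal XP|\le|Y(W)|+\sum_{j=1}^g\sum_{\rho\in G_j}h_W(\alpha_\rho).$$
Lemma 3 and (5) bound the first term by $(1-\varepsilon)n|W|$. Lemma 4 and (ii) bound each inner sum by $\sqrt{mt}\,|\Lambda|$. Since $g\le4n/m$ and $t<1/\varepsilon$,
$$|\mathcal XP|\le(1-\varepsilon)\,n|W|+\frac{4n}{\sqrt{\varepsilon m}}\,|\Lambda|.\tag{9}$$

Combining (7), (8) and (9),
$$\frac{2\varepsilon^2}9\le\frac{2\varepsilon}3\cdot\frac{|W|}{|\Lambda|}\le\frac4{\sqrt{\varepsilon m}}.$$
This says $m\le324\,\varepsilon^{-5}$, a contradiction. ∎

## 5. Local operators are thin and spreading

Fix positive integers $d,\ell,s$, and let
$$B=\mathbb F^d\otimes(\mathbb F^2)^{\otimes\ell},\qquad D=\dim B=d\,2^\ell.$$
Index the standard basis $(e_i)$ of $B$ by $\Omega=\{0,\dots,D-1\}$. An index $i$ consists of its *head* $\lfloor i/2^\ell\rfloor\in\{0,\dots,d-1\}$ and its $\ell$ lowest binary digits, which we call its *bits*. Let $\operatorname{dist}(i,j)$ be the number of bits in which $i$ and $j$ differ, ignoring the heads.

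An *elementary operator* is a matrix
$$E_{\mu\nu}\otimes M_1\otimes\dots\otimes M_\ell.$$
Here $E_{\mu\nu}$ is a $d\times d$ matrix unit, at most $s$ of the $M_j$ are $2\times2$ matrix units, and the other $M_j$ are identity matrices.

Such an operator tests the head and at most $s$ bits of an index. It overwrites them with fixed values if the test succeeds, and returns zero otherwise. In particular, it has entries in $\{0,1\}$, and there is an integer $\sigma$ such that it sends every $e_i$ either to $e_{i+\sigma}$ or to $0$.

Let $\mathcal L\subseteq\operatorname{End}(B)$ be the span of the elementary operators. It contains the identity.

**Proposition 6.** The space $\mathcal L$ is $(D/d)$-thin. Moreover, let $N\ge1$ be an integer, let $0<\eta<1$ with $\eta D\ge1$, and put
$$\delta=\frac\eta{3N},\qquad\tau=\Bigl\lceil\sqrt{2\ell\ln(1/\delta)}\Bigr\rceil.$$
If $s\ge N(\tau+1)$, then $\mathcal L$ is $(N,\eta)$-spreading.

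We need two lemmas. The first finds a grading of $U$ for which the leading terms of a full subspace are well distributed.

Suppose $U=\bigoplus_{w\ge0}U_w$, with integer indices $w$. For $z\in B\otimes U$, write $z=\sum_{i,w}e_i\otimes z_{i,w}$ with $z_{i,w}\in U_w$. Given $P\subseteq B\otimes U$, define
$$\Phi_\gamma=\bigoplus_{i+w\le\gamma}e_i\otimes U_w,\qquad V_{i,w}=\{z_{i,w}:z\in P\cap\Phi_{i+w}\}\subseteq U_w.$$

**Lemma 7.** Let $L$ be a positive integer and let $P\subseteq B\otimes U$ be $L$-full. There is a decomposition $U=\bigoplus_{w\ge0}U_w$ such that, for every $w$ and every proper subspace $H\subsetneq U_w$, at least $L$ indices $i\in\Omega$ satisfy $V_{i,w}\not\subseteq H$.

*Proof.* To a decomposition, assign the number
$$\Psi=\sum_{\gamma\ge0}\Bigl(\dim P-\dim(P\cap\Phi_\gamma)-L\sum_{w>\gamma}\dim U_w\Bigr).$$
Only finitely many summands are nonzero. Since $\Phi_\gamma\subseteq B\otimes\bigoplus_{w\le\gamma}U_w$, fullness shows that each summand is a nonnegative integer. Choose a decomposition minimizing $\Psi$.

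It suffices to treat a hyperplane $H\subset U_w$. Write $U_w=H\oplus\mathbb Fx$. Form a new decomposition by replacing $U_w$ with $H$, and $U_{w+1}$ with $U_{w+1}\oplus\mathbb Fx$. This increases $\sum_{\gamma\ge0}\sum_{w'>\gamma}\dim U_{w'}$ by one.

The space $\Phi_\gamma$ changes only when $\gamma=i+w$ for some $i\in\Omega$. In that case it is replaced by its hyperplane $\{z\in\Phi_\gamma:z_{i,w}\in H\}$. So $\dim(P\cap\Phi_\gamma)$ drops by one if $V_{i,w}\not\subseteq H$, and is unchanged otherwise.

The total change in $\Psi$ is therefore $\#\{i:V_{i,w}\not\subseteq H\}-L$. By minimality, it is nonnegative. ∎

**Lemma 8.** Let $N,\delta,\tau$ be as in Proposition 6, and let $\dim V\le N$. Let $V_i\subseteq V$, for $i\in\Omega$, be subspaces. Suppose that for every proper subspace $H\subsetneq V$, at least $\delta D$ indices satisfy $V_i\not\subseteq H$. Then
$$\sum_{i:\ \operatorname{dist}(i,j)\le N\tau}V_i=V$$
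for all but at most $3N\delta D$ indices $j$.

*Proof.* We first recall a standard concentration fact.

$(*)$ Any two subsets of $\Omega$, each of size at least $\delta D$, are at distance at most $\tau$.

McDiarmid's inequality [McD] states the following. Suppose $\psi:\{0,1\}^\ell\to\mathbb R$ changes by at most $1$ when one bit changes. Then, for uniform input and $x\ge0$, each of the events $\psi\ge\mathbb E\psi+x$ and $\psi\le\mathbb E\psi-x$ has probability at most $\exp(-2x^2/\ell)$.

Project the two sets to $\{0,1\}^\ell$, where both have density at least $\delta$. Let $\psi$ be the distance to the first set, and put $x_0=\sqrt{(\ell/2)\ln(1/\delta)}$. The lower tail gives $\mathbb E\psi\le x_0$. The upper tail shows that the second set contains a point with $\psi\le\mathbb E\psi+x_0\le\tau$. This proves $(*)$.

Now put $H_e(j)=\sum_{\operatorname{dist}(i,j)\le e\tau}V_i$. For $0\le e<\dim V$, let
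$$J_e=\{j:\dim H_e(j)=\dim H_{e+1}(j)=e\}.$$
If the conclusion fails at $j$, then $j$ lies in some $J_e$: take the least $e\ge0$ with $\dim H_{e+1}(j)\le e$. It therefore suffices to show that $\#J_e<3\delta D$.

Partition $J_e$ into classes according to the subspace $H_e(j)$. If $j,j'\in J_e$ are at distance at most $\tau$, then
$$H_e(j')\subseteq H_{e+1}(j)=H_e(j),$$
so they lie in the same class.

Every class has fewer than $\delta D$ elements. Otherwise, let $H$ be its subspace, which is proper. By $(*)$, some $j$ in the class is within distance $\tau$ of an index $i$ with $V_i\not\subseteq H$. This contradicts $V_i\subseteq H_{e+1}(j)=H$.

If $\#J_e\ge3\delta D$, some union of classes therefore has size in $[\delta D,2\delta D)$. This union and its complement in $J_e$ both have size at least $\delta D$, and they are at distance greater than $\tau$. This contradicts $(*)$. ∎

*Proof of Proposition 6.* For thinness, let $x_0$ be the first standard basis vector of $\mathbb F^d$, and consider
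$$\varphi(X,x)=X\cdot(x_0x^{\mathsf T}\otimes I)\qquad(X\in\mathcal L,\ x\in\mathbb F^d).$$
Its values lie in $\mathcal L$ and have rank at most $2^\ell=D/d$. They include every elementary operator, because $E_{\mu\nu}\otimes M=(E_{\mu0}\otimes M)(E_{0\nu}\otimes I)$.

For spreading, let $\dim U\le N$, and let $P\subseteq B\otimes U$ be $\eta D$-full. Apply Lemma 7 with $L=\lfloor\eta D\rfloor\ge\eta D/2\ge\delta D$.

**Claim.** If $\operatorname{dist}(i,j)\le N\tau$ and $y\in V_{i,w}$, then $\mathcal LP$ contains an element of $e_j\otimes y+\Phi_{j+w-1}$.

To see this, choose $z\in P\cap\Phi_{i+w}$ with $z_{i,w}=y$. The part of $z$ of degree $i+w$ is
$$\sum_{i'+w'=i+w}e_{i'}\otimes z_{i',w'}.$$
At most $N$ of the spaces $U_{w'}$ are nonzero, so at most $N-1$ indices $i'\ne i$ occur in this sum.

Form a set $S$ of bit positions as follows. Include all positions where $i$ and $j$ differ. For each occurring $i'\ne i$ with the same head as $i$, include one position where $i'$ and $i$ differ. Then $\#S\le N\tau+N\le s$.

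Let $X$ be the elementary operator that tests whether the head and the bits in $S$ agree with those of $i$, and overwrites them with those of $j$. It sends $e_i$ to $e_j$ and kills the other occurring $e_{i'}$. It shifts every surviving index by $j-i$, so $X\Phi_{i+w-1}\subseteq\Phi_{j+w-1}$. Hence $Xz\in e_j\otimes y+\Phi_{j+w-1}$, which proves the claim.

Now consider the associated graded space
$$\bigoplus_\gamma\ (\mathcal LP\cap\Phi_\gamma)\big/(\mathcal LP\cap\Phi_{\gamma-1})\ \subseteq\ \bigoplus_{j,w}e_j\otimes U_w.$$
It has the same dimension as $\mathcal LP$. By the claim, it contains $e_j\otimes V_{i,w}$ whenever $\operatorname{dist}(i,j)\le N\tau$. For each $w$, Lemma 8 shows that it contains $e_j\otimes U_w$ for all but at most $3N\delta D=\eta D$ indices $j$. Therefore $\dim\mathcal LP\ge(1-\eta)D\dim U$. ∎

For cubic forms we need a version with symmetric matrices. Let $\mathcal S=\{X+X^{\mathsf T}:X\in\mathcal L\}$.

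**Proposition 9.** The space $\mathcal S$ is $(2D/d)$-thin. If $\mathcal L$ is $(N,\eta/2)$-spreading and $d\ge2N/\eta$, then $\mathcal S$ is $(N,\eta)$-spreading.

*Proof.* For thinness, use the map $\varphi+\varphi^{\mathsf T}$.

Let $P\subseteq B\otimes U$ be $\eta D$-full, with $\dim U\le N$. For each head $\mu$, let $\Pi_\mu=E_{\mu\mu}\otimes I$ and $P^\mu=\{z\in P:\Pi_\mu z=0\}$. The codimension of $P^\mu$ in $P$ is at most $ND/d\le\eta D/2$. So the dimension of its image in any $B\otimes(U/U')$ is at most $\eta D/2$ less than that of $P$. Hence $P^\mu$ is $(\eta D/2)$-full.

If $X=E_{\mu\nu}\otimes M$ is elementary, then $X^{\mathsf T}$ kills $P^\mu$. Thus $(X+X^{\mathsf T})z=Xz$ for $z\in P^\mu$, and so $\mathcal SP\supseteq\Pi_\mu\mathcal LP^\mu$. The space $\mathcal LP^\mu$ is stable under all the $E_{\nu\nu'}\otimes I$, which gives
$$\dim\Pi_\mu\mathcal LP^\mu=\frac1d\dim\mathcal LP^\mu\ge(1-\eta)\frac Dd\dim U.$$
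The $d$ spaces $\Pi_\mu\mathcal LP^\mu$ lie in distinct direct summands of $B\otimes U$. Adding their dimensions finishes the proof. ∎

## 6. Proof of Theorem 1

We use the following form of the classical substitution method.

**Lemma 10.** Let $\mathcal X$ be a space of matrices. Fix a set of rows and a set of columns, and let $\mathcal X'$ be the space of the corresponding submatrices. If this submatrix vanishes on a subspace $\mathcal K\subseteq\mathcal X$, then
$$R(\mathcal X)\ge\dim\mathcal K+R(\mathcal X').$$

*Proof.* In an optimal decomposition of the form (4), the $a_\rho$ span $\mathcal X^*$. Choose $\dim\mathcal K$ of them that restrict to a basis of $\mathcal K^*$. Their common kernel is a complement of $\mathcal K$ in $\mathcal X$, so it maps onto $\mathcal X'$. It lies in the span of the remaining $R(\mathcal X)-\dim\mathcal K$ rank-one matrices. ∎

### Parameters

Let $n$ be large. Let $\ell$ be the largest integer with $\ell2^\ell\le n-1$, and put
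$$d=\Bigl\lfloor\frac{n-1}{2^\ell}\Bigr\rfloor,\qquad D=d\,2^\ell,\qquad s=\lceil\ell^{2/3}\rceil.$$
Then $\ell\le d<2\ell+2$ and $n-n/\ell\le D\le n-1$.

Label the elementary operators by a pair $(\mu,\nu)$ and a list of $s$ items. Each item is either blank, or a bit position together with a $2\times2$ matrix unit. A label that repeats a position denotes the zero matrix. This gives a list $X_1,\dots,X_k$ spanning $\mathcal L$, where
$$k=d^2(4\ell+1)^s=2^{O(\ell^{2/3}\log\ell)}=n^{o(1)}.$$
Any entry of any $X_j$ can be computed in time polynomial in $\log n$.

For the analysis, put
$$m=\Bigl\lfloor\tfrac17\log_2\ell\Bigr\rfloor,\qquad N=2^m\le\ell^{1/7},\qquad\varepsilon=(325/m)^{1/5}.$$
Then $m>324\,\varepsilon^{-5}$ and $\varepsilon=O((\log\log n)^{-1/5})$. In particular, $\varepsilon<1$ for large $n$.

Apply Proposition 6 with $\eta=\varepsilon/6$. For large $n$, we have $\eta D\ge1$ and
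$$N(\tau+1)=O\bigl(\ell^{9/14}\sqrt{\log\ell}\bigr)\le s,\qquad d\ge\frac{6N}\varepsilon\ge\frac{6m}\varepsilon.$$
By Propositions 6 and 9, both $\mathcal L$ and $\mathcal S$ are $\frac{\varepsilon D}{3m}$-thin and $(2^m,\varepsilon/3)$-spreading. The identity lies in $\mathcal L$, and it lies in $\mathcal S$ when the characteristic is not $2$. Theorem 2 gives
$$R(\mathcal L)\ge4(1-\varepsilon)D=4n-O(\Delta(n))\tag{10}$$
over every field. The same bound holds for $R(\mathcal S)$ in characteristic other than $2$.

### The four constructions

**(b)** Pad $X_1,\dots,X_k$ with zeros to size $n\times n$, and take them as the slices. The bound is (10).

**(a)** Take the $k$ slices from (b), together with $n-k$ distinct matrix units in the last column. Since $D\le n-1$, the new slices vanish on the upper left $D\times D$ block. By Lemma 10, this $n\times n\times n$ tensor has rank at least
$$(n-k)+R(\mathcal L)\ge5n-O(\Delta(n)).$$

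**(c)** Apply (b) with $n^q$ in place of $n$. For fixed $q$ and large $n$, there are at most $n$ slices. Pad to format $n\times n^q\times n^q$, and split each of the last two indices into $q$ indices of range $n$. A rank-one tensor of order $2q+1$ still has rank one after the indices are regrouped. So the rank is at least $(4-o(1))n^q$.

**(d)** Choose the parameters for $n-\lceil\sqrt n\rceil$ in place of $n$, so that $k+D\le n$ for large $n$. Let
$$f(x,y)=\sum_{j=1}^k x_j\;y^{\mathsf T}X_j\,y\qquad(x\in\mathbb F^k,\ y\in\mathbb F^D).$$
Each $X_j$ is supported on a single diagonal, so all coefficients of $f$ are $0$ or $1$.

Let $\mathcal H$ be the space of Hessian matrices of the directional derivatives of $f$. If $f$ is a linear combination of $r$ cubes of linear forms, then $R(\mathcal H)\le r$.

The $(y,y)$ blocks of the matrices in $\mathcal H$ form the space $\mathcal S$. For a derivative in a direction $y_0\in\mathbb F^D$, the $(y,y)$ block is zero, and the mixed block consists of the vectors $(X_j+X_j^{\mathsf T})y_0$. Since $I\in\mathcal S$, these all vanish only if $y_0=0$. So these Hessians form a $D$-dimensional subspace on which the $(y,y)$ block vanishes. Lemma 10 gives
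$$r\ge D+R(\mathcal S)\ge5n-O(\Delta(n)).\qquad∎$$

## 7. What remains open

The bounds are asymptotic, and the error term decays very slowly. They concern rank and not border rank, because Step 3 uses exact vanishing on $B_0$, which need not hold for nearby tensors. The border rank part of Lovitz's question therefore remains open, as does the problem of a superlinear lower bound for explicit tensors.
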